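\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\U}{\mathcal U}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\N}{\mathcal N}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\supp}{supp}
\title{A Counterexample to Mather's Escape Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Tonelli Lagrangians, generic potentials, escaping orbits, Arnold diffusion}

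\begin{document}
\begin{abstract}
We disprove Mather's conjecture on generic escape for time-periodic
Lagrangian systems. On every sphere of dimension at least three we construct
a smooth Tonelli Lagrangian whose flow stays complete when any smooth
time-periodic potential is added. For a residual set of these potentials in
the $C^\infty$ topology, no orbit tends to infinity in either time direction.
The cause is not an invariant barrier. For every potential, orbits starting
in one compact set reach arbitrarily large speeds.
\end{abstract}
\maketitle

\section{Introduction}

We ask whether a generic time-periodic force must drive some orbit of a
convex Lagrangian system to infinity. Mather conjectured in 1993 that it must,
as soon as there are two degrees of freedom~\cite[Section~13]{Mather}.
We construct systems for which the opposite behavior is generic.

\subsection{Setting and the conjecture}

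Let $M$ be a closed manifold and $\mathbb T=\mathbb R/\mathbb Z$. A function
$L_0\in C^\infty(TM\times\mathbb T)$ is a \emph{Tonelli Lagrangian} if it is
superlinear in the velocity, with positive definite Hessian. An orbit
\emph{escapes} if it leaves each compact subset of $TM\times\mathbb T$ and
never returns.

We use the conjecture in the form recalled in~\cite[Section~1.4]{Du}.
Suppose that $\dim M\geq2$ and that $L_0+\psi$ has a complete
Euler--Lagrange flow for all $\psi\in C^\infty(M\times\mathbb T)$.
The conjecture asserts that $L_0+\psi$ has an escaping orbit for a residual
set of~$\psi$.

\subsection{Generic absence of escape}

\begin{theorem}\label{thm:main}
For every $n\geq3$ there is a Tonelli Lagrangian
$L_0\in C^\infty(TS^n\times\mathbb T)$ with the following properties.
\begin{enumerate}
\item The flow of $L_0+\psi$ is complete for every
$\psi\in C^\infty(S^n\times\mathbb T)$.
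\item For $\psi$ in a residual subset of $C^\infty(S^n\times\mathbb T)$,
every orbit of $L_0+\psi$ satisfies
\[
 \liminf_{t\to+\infty}|\dot q(t)|<\infty
 \qquad\text{and}\qquad
 \liminf_{t\to-\infty}|\dot q(t)|<\infty .
\]
\end{enumerate}
\end{theorem}

Thus the potentials with an escaping orbit form a meager set. Nevertheless,
there is diffusion over arbitrarily large ranges of energy.

\begin{theorem}\label{thm:diffusion}
The Lagrangian in Theorem~\ref{thm:main} can be chosen so that, for every
smooth $\psi$, the forward orbits of some compact subset of
$TS^n\times\mathbb T$ have unbounded union.
\end{theorem}

\subsection{Relation to earlier work}

Escape is known for generic time-periodic perturbations of geodesic flows
that have a hyperbolic closed geodesic with a transverse homoclinic orbit.
This line of work began with Mather's acceleration theorem; see Bolotin and
Treschev~\cite{BT}, Delshams, de la Llave and Seara~\cite{DLS}, Gelfreich and
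Turaev~\cite{GT}, and Gidea and de la Llave~\cite{GL}. Variational criteria
for connecting orbits are given in~\cite{Mather,Bernard}.

Du~\cite{Du} proved generic linear escape for twist maps in the
$C^{1,\alpha}$ topology. He also gave two negative examples. One excludes only
linear growth, and the other has one degree of freedom and rests on KAM
circles. Neither contradicts the conjecture. From these examples we take the
idea of building a dense sequence of potentials into the system at higher and
higher energies.

Three other known ideas enter. Lemma~\ref{lem:hit} follows the conjugation
method of Anosov and Katok~\cite{AK,Katok} and of Fathi and Herman~\cite{FH}.
Lemma~\ref{lem:program} is an ensemble controllability statement in the spirit
of~\cite{ABS}. The use of the periodic geodesic flow as a source of positivity
in Lemma~\ref{lem:convex} is modeled on the positive loops of~\cite{EP}.

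Our Lagrangian is not of mechanical type, and the construction uses the
periodic geodesic flow of the sphere. We make no claim about tori or about
mechanical Lagrangians. We also do not exclude unbounded orbits that return
infinitely often to a compact set.

\subsection{Outline of the proofs}

We build the Hamiltonian in stages. Each stage treats one potential $U$ from a
countable dense set. For this potential we create an invariant hypersurface at
high energy, called a \emph{wall}. The wall has thin fingers that reach down to
low energy, and every orbit on the wall visits their tips. For potentials near
$U$ the wall may break. However, an orbit that crosses it must follow it for a
long time, and so must return to low energy. A generic potential is close to
infinitely many of the potentials~$U$.

There are two difficulties. First, each finger must pass through all earlier
walls, which were designed for other potentials. We therefore keep a
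\emph{channel} open for all potentials. The errors that a potential causes in
the channel are corrected at high energy by the action of the same potential.

Second, the Hamiltonian must be convex. We show that any compactly supported
Hamiltonian diffeomorphism at high energy has a convex generator, at the price
of $N$ twists along the geodesic flow. These twists wind up the finger, so the
diffeomorphism must also undo them. By spreading this task over many small
regions, we reduce its own price to $N/2$ twists. This closes the construction.

Section~\ref{sec:pre} contains the tools. Section~\ref{sec:channel} defines
channels, Section~\ref{sec:step} carries out one stage, and
Section~\ref{sec:end} proves both theorems.

\section{Preliminaries}\label{sec:pre}

\subsection{Hamiltonians, potentials, and traps}

Fix $n\geq3$ and give $S^n$ the round metric. Let $P=T^*S^n$, with projection
$\pi$. Write
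\[
 r=|p|,\qquad \langle p\rangle=\sqrt{1+r^2},\qquad
 P_*=\{r>0\},\qquad Y=\{r=1\}.
\]
The flow $g^\theta$ of $r$ is a free circle action on $P_*$ of period $2\pi$.
A map is \emph{homogeneous} if it commutes with scaling of the fibers.
A \emph{contact map} is the time-one map of a time-dependent Hamiltonian on
$P_*$ that is homogeneous of degree one. Such maps correspond to
contactomorphisms of $Y$ isotopic to the identity.

We measure distances and derivatives on $P$ in a metric which, for $r\geq1$,
is the product of $(d\log r)^2$ and a $g^\theta$-invariant metric on $Y$.
A Hamiltonian with bounded gradient then has a vector field of size $O(1/r)$.

The flow of $K$ is denoted by $\phi_K^t$. Let $\G(R)$ be the group of time-one
maps of complete Hamiltonian isotopies whose Hamiltonians vanish near
$\{r\leq R\}$. Cutting off the Hamiltonian at a high level splits any
$\Phi\in\G(R)$ as
\begin{equation}\label{eq:split}
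 \Phi=\Phi_c\Phi_\infty,\qquad
 \Phi_c\in\Ham_c(\{r>R\}),\quad\Phi_\infty\in\G(R^*),
\end{equation}
with $R^*$ as large as we wish.

A Hamiltonian is \emph{tame} if it differs from some $c(t)\langle p\rangle$ by
a function that is bounded with all derivatives. It is \emph{admissible} if it
is tame, $1$-periodic in time, and $\partial_p^2H>0$. Convexity always refers
to $p$. We write $f^H_\psi$ for the time-one map of $H+\psi$.

Functions of $t$ do not affect the flow, so we normalize potentials by
$\int\psi(q,t)\,dq=0$. For $l\geq0$, let $\U_l$ be the set of smooth normalized
potentials with $\|\psi\|_{C^4}<l+1$. Its closure $\K_l$ in $C^3$ is compact
and convex.

Given a smooth reference potential $U$, the \emph{error map} is
\[
 \E^H_\psi=f^H_\psi\,(f^H_U)^{-1}.
\]
It is the time-one map of the Hamiltonian
\begin{equation}\label{eq:error}
 (\psi-U)\bigl(\pi\,\phi^t_{H+U}(f_U^H)^{-1}z,\,t\bigr).
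\end{equation}
If $H$ is tame, it therefore moves points by $O(1/r)$, uniformly on each $\K_l$.

\begin{definition}
A \emph{$(j,m)$-trap} for a homeomorphism $f$ of $P$ is a pair of compact sets
$\Omega,\Gamma$ such that
\[
 \{r\leq j\}\subset\Omega\cup\Gamma,\qquad
 f^{\pm1}(\Omega)\subset\Int(\Omega\cup\Gamma),
\]
and every point of $\Gamma$ has a forward and a backward iterate of order at
least $m$ in $\{r<j+1\}$.
\end{definition}

By compactness, a trap involves orbit segments of bounded length, and it
persists under small perturbations of $f$. A half-orbit starting in
$\{r\leq j\}$ either stays in $\Omega$ or meets $\Gamma$. In the second case it
visits $\{r<j+1\}$ after at least $m$ steps.

\subsection{Convex generators}

A function $K$ on $\{r\geq1\}$ is a \emph{symbol} if $K/r$ is smooth in
$(y,1/r)\in Y\times[0,1]$. Let $\|K\|$ be the $C^2$ norm of $K/r$ in these
variables, maximized over time. The flow of a symbol extends smoothly to
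$1/r=0$, and composition with it preserves symbols. In radial and tangential
directions,
\begin{equation}\label{eq:hess}
 \pm\,\partial_p^2K\leq C\|K\|\,\mathbf q,\qquad
 \mathbf q=r^{-3}dr^2+r^{-1}|dp^\perp|^2 .
\end{equation}
To see this, compare the Hessians of the homogeneous functions $sK(p/s)$ and
$|(p,s)|$, and set $s=1$.

\begin{lemma}\label{lem:convex}
There is a smooth convex function $h$, with $h=0$ on $[0,1]$ and with $h'$
equal to a positive multiple of $2\pi$ on $[2,\infty)$, such that the following
holds. For $R\geq1$, let $h_R=Rh(r/R)$ and $D_R=\phi^1_{h_R}$. There is
$\mu=\mu(R)>0$ such that, if $K$ has compact support in $\{r>2R\}$ and
$\|K\|\leq\mu N$ with $N\in\mathbb N$, then $\phi_K^1D_R^N$ is the time-one map
of a tame convex Hamiltonian vanishing for $r\leq R$ and for $t$ near $0$
and~$1$.
\end{lemma}

The twist $D_R$ is the identity outside $\{R<r<2R\}$. In particular it commutes
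with $\G(2R)$.

\begin{proof}
Scaling, concatenation, and monotone changes of time preserve convexity. We may
therefore take $R=N=1$ and ignore the condition on $t$. Choose convex functions
$h_1,h_2$ vanishing on $[0,1]$. Let $h_1''>0$ on $(1,1.5)$ and $h_1'=1$ beyond.
Let $h_2''>0$ on $(1,2)$ and $h_2'=1$ beyond. Let $\beta(r)$ be $0$ for
$r\leq1.2$ and $1$ for $r\geq1.4$.

The ambient coordinates on $P\subset\mathbb R^{2n+2}$ satisfy
$\sum_i\{q_i,p_i/r\}=\pm(n-1)/r$, since this sum is, up to sign, the fiberwise
divergence of $p/r$. Concatenate the commutators of the flows of $q_i$ and
$p_i/r$. This gives a Hamiltonian $a_t$, homogeneous of degree zero, such that
$\phi^1_{\eps a}$ agrees with the time-one map of $-(n-1)\eps^2/r$ up to
$O(\eps^3)$. For $m\in\mathbb N$ set
\[
 H^\eps=2\pi m\,h_1+\eps\beta\,a_t\circ g^{-2\pi mt}+\eps^2\beta/r .
\]
For $r\geq1.4$, the radial entry of its Hessian is at least $2\eps^2r^{-3}$.
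The mixed entries are at most $C\eps r^{-2}$, and the tangential block is at
least $(cm-C\eps)/r$. Here $c,C>0$ do not depend on $m$. Fix $m$ large. Then
$H^\eps$ is convex on $\{r\geq1.4\}$ for small $\eps$. It is convex elsewhere
because $h_1''>0$ on $[1.2,1.4]$.

Write $\phi^1_{H^\eps}=\phi^1_{H^0}\Psi_\eps$. On $\{r\geq1.6\}$, the map
$\Psi_\eps$ is the time-one map of $\eps a_t+\eps^2/r$. Hence the isotopy
$t\mapsto\Psi_{t\eps}^{-1}$ is generated by a bounded symbol $\bar K_t$ that
vanishes for $r\leq1.2$, has norm $O(\eps)$, and satisfies
\[
 \bar K_t=2(n-2)t\eps^2/r+O(t\eps^3)\qquad(r\geq1.7)
\]
in the norm $\|\cdot\|$. Let $\varphi^t$ be the flow of $2\pi h_2$. The isotopy
$\varphi^{t-1}\Psi_{t\eps}^{-1}\varphi^1$ has Hamiltonian
$2\pi h_2+\bar K_t\circ\varphi^{1-t}$. For small $\eps$ this is convex on
$\{r\leq1.7\}$. By~\eqref{eq:hess}, its Hessian is at least
$ct\eps^2\mathbf q$ on $\{r\geq1.7\}$. Fix such an $\eps$.

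Now replace $\Psi_{t\eps}^{-1}$ by $\Psi_{t\eps}^{-1}\phi_K^{\vartheta(t)}$,
where $\vartheta=0$ on $[0,1/2]$ and $\vartheta(1)=1$. This adds a term of norm
at most $C\|K\|$, supported in $\{r>1.7,\ t\geq1/2\}$. Convexity persists if
$\|K\|$ is small. Follow this isotopy by the flow of $H^\eps$. The resulting map
is $\phi^1_{H^0}\phi_K^1\varphi^1=\phi_K^1D_1$, with $h=2\pi(mh_1+h_2)$.
\end{proof}

\begin{lemma}\label{lem:insert}
Let $H$ be admissible, let $U$ be a smooth potential, and let $R^*>0$. Let
$\Psi$ be the time-one map of a tame convex Hamiltonian $G$ that vanishes for
$r\leq R$ and for $t$ near $0$ and $1$. For small $\alpha>0$ there are admissible
Hamiltonians $H^\alpha$ such that:
\begin{enumerate}
\item $f_U^{H^\alpha}\in f_U^H\Psi\,\G(R^*)$;
\item $f_\psi^{H^\alpha}\to f_\psi^H\Psi$ as $\alpha\to0$, together with the
inverses, uniformly on $P\times\K_l$ for each~$l$;
\item $H^\alpha-H$ is the sum of a nonnegative convex function supported in
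$\{r\geq R,\ 0\leq t\leq\alpha\}$ and a function that tends to zero in
$C^\infty$ with support in a fixed compact set.
\end{enumerate}
\end{lemma}

\begin{proof}
Add $\alpha^{-1}G(\cdot,t/\alpha)$ to $H$ for $0\leq t\leq\alpha$. In the time
$t/\alpha$, the total Hamiltonian on this interval is $G+\alpha(H+\psi)$. All
vector fields involved are bounded and uniformly Lipschitz. This gives (2).

For $\psi=U$ the time-one map is $\Upsilon_\alpha f_U^H\Psi$, where
$\Upsilon_\alpha$ is a smooth Hamiltonian isotopy starting at the identity. Cut
off the Hamiltonian of $t\mapsto\Upsilon_{t\alpha}^{-1}$ outside a large ball.
Composition on the left with its time-one map is achieved by a perturbation of
size $O(\alpha)$ during $1/2<t<1$, with fixed compact support. This gives (1)
and (3).
\end{proof}

\subsection{Charts}

Our model space is
\[
 \HH=\{(x,\xi)\in T^*\mathbb R^n:\xi_1>0\},
\]
with metric $|dx|^2+|d\xi|^2/\xi_1^2$. We write $x=(x_1,x')$ and
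$\xi=(\xi_1,\xi')$, and call $\xi_1$ the \emph{height}. For $X\subset\HH$ put
$X[s]=X\cap\{\xi_1\geq s\}$. Define
\[
 C_a=\{|x|\leq a,\ |\xi'|\leq a\xi_1\},\qquad
 \widehat C_a=C_a[1/a],\qquad A=\{x=0,\ \xi'=0\}.
\]
For $\lambda\geq1$, the symplectic dilation
\[
 \delta_\lambda(x,\xi)=(\lambda^{-2}x_1,\lambda^{-1}x',\lambda^2\xi_1,\lambda\xi')
\]
maps $C_a[s]$ into $C_{a/\lambda}[\lambda^2s]$.

A \emph{chart} on $C_a$ is a homogeneous symplectic embedding $u$ of a conic
neighborhood of $C_a$ into $P_*$. Its \emph{image} is $u(C_a)$. Suppose that a
map moves points by $O(1/r)$. Read in the chart $u\delta_\lambda$, at points
where $r$ is large, it satisfies
\begin{equation}\label{eq:dilated}
 |\Delta x|\leq C/\xi_1,\qquad|\Delta\xi|\leq C/\lambda,
\end{equation}
with $C$ independent of $\lambda\geq1$.

An isotopy of homogeneous symplectic embeddings is generated by a homogeneous
Hamiltonian. Cutting this Hamiltonian off extends the isotopy to $P_*$, with
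support near its trace. We call this \emph{isotopy extension}.

\begin{lemma}\label{lem:charts}
\textup{(a)} Let $V$ be a finite union of disjoint images of charts. Let
$u_i,v_i$ be finitely many charts on $C_{a_i}$ that map $C_{a_i}[s_i]$ into
$\{r>R\}$. Suppose that the images of the $u_i$ are disjoint from each other
and from $V$, and likewise for the $v_i$. Then some $\Phi\in\G(R)$, equal to a
contact map near infinity, is the identity on $V$ and satisfies $\Phi u_i=v_i$
on $C_{a_i}[s_i]$.

\textup{(b)} Let $\chi$ be a contact map, and let the charts $u_i=\chi^iu_0$ on
$C_2$, $0\leq i\leq I$, have disjoint images. There is a homogeneous isotopy
$\zeta_t$, equal to the identity on $u_i(C_2)$ for $i<I$, such that
$\chi\zeta_1$ is conjugate to $g^{2\pi/(I+1)}$ by a contact map.

\textup{(c)} There are a chart $u_*$ on $C_1$ and a set $Z$, with
$A\subset Z\subset\Int C_1$, such that $u_*(Z)$ is the cone over an orbit of
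$g^\theta$. Given finitely many charts $u_i$ on $C_1$ with disjoint images,
there are a contact map $\Theta$ and rotations $\rho_i\in SO(n+1)$ with
$\Theta u_i=\rho_iu_*$ near~$Z$.
\end{lemma}

\begin{proof}
(a) The complement of $V$ is connected. Join the rays $u_i(A)$ to the rays
$v_i(A)$ through distinct rays outside $V$. Germs of Darboux charts at a point
form a connected space \cite[Section~2.6]{Geiges}. Thus these paths lift to
paths of germs $w_{i,t}$ from $u_i$ to $v_i$. Deform $u_i$ to
$u_i\delta_\lambda$, follow $w_{i,t}\delta_\lambda$, and deform
$v_i\delta_\lambda$ to $v_i$. For large $\lambda$ the images remain disjoint and
avoid $V$, and the images of $C_{a_i}[s_i]$ remain in $\{r>R\}$. Extend this
isotopy and cut it off near $\{r\leq R\}$.

(b) Join $\chi$ to $g^{2\pi/(I+1)}$ by contact maps $\chi_t$. Let $y\in Y$
represent $u_0(A)$. We can arrange that $\chi_t^iy\neq y$ for all $t$ and
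$1\leq i\leq I$, by induction on $i$. Indeed, a perturbation of $\chi_t$ near
$\chi_t^{i-1}y$ moves the curve $t\mapsto\chi_t^iy$ off $y$.

First deform $u_i$ to $u_i\delta_\lambda$, keeping $\chi_t=\chi$. Then follow
the charts $\chi_t^iu_0\delta_\lambda$, which have disjoint images for large
$\lambda$. Isotopy extension gives $\Xi_t$ with
$\Xi_tu_{i+1}=\chi_t\Xi_tu_i$. Take $\zeta_t=\chi^{-1}\Xi_t^{-1}\chi_t\Xi_t$.

(c) In stereographic coordinates, the unit circle of the $(q_1,q_2)$-plane is a
closed geodesic, and $p_n=0$ along it. Choose a homogeneous diffeomorphism from
$\{\xi_1>0\}$ onto the complement of the closed negative $p_n$-axis. Its
cotangent lift embeds $\HH$ in $P_*$, and the image contains the cone over the
geodesic. Compose with a translation, a shear, and a dilation to obtain $u_*$.

By (a) there are contact maps $\chi_i$ with $\chi_iu_*=u_i$. Choose rotations
for which the cones $\rho_iu_*(Z)$ are disjoint, and join each $\chi_i$ to
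$\rho_i$. Since $\dim Y\geq5$, a generic perturbation of these paths keeps the
moving circles disjoint. Isotopy extension gives $\Theta$.
\end{proof}

We fix $u_*$ and $Z$, and put $\varrho=r\circ u_*$. A \emph{tube} is a set
$\T\subset\Int C_1$ such that $u_*(\T)$ is a closed, conic,
$g^\theta$-invariant tubular neighborhood of $u_*(Z)$.

\begin{lemma}\label{lem:lift}
For every tube $\T$ and $b>5$ there is $\eta_0\in(0,1/100)$ with the following
property. Let $0<\beta<s$ and $\gamma=A\cap\{\beta\leq\xi_1\leq3s\}$. Let $\N$
be an open set containing $\gamma$, $\Int\T[s]$, and $\Int C_1[bs]$. Then
$\gamma$ has a neighborhood $O'$ such that the set
\[
 X=O'\cup\{w:\operatorname{dist}(w,Z[3s])<\eta_0\}
\]
lies in $\N\cap\T$ and can be mapped above any given height by an element of
$\Ham_c(\N)$.
\end{lemma}

\begin{proof}
By scaling, let $s=1$. Near a closed orbit, $Y$ is $S^1\times\mathbb C^{n-1}$
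with contact form $d\theta+\operatorname{Im}(\bar z\cdot dz)$. On the velocity
of the curve $\theta\mapsto(\theta,t\eps e^{-im\theta},0,\dots,0)$, this form
equals $1-mt^2\eps^2$. Take $m$ large and $1-m\eps^2$ small and positive. An
isotopy of parametrized transverse knots extends to a contact isotopy supported
near its trace \cite[Section~2.6]{Geiges}. We obtain a homogeneous isotopy
supported in $\Int\T$. It moves the rays of $Z$ by $O(\eps)$ and multiplies
$\varrho$ on them by $(1-mt^2\eps^2)^{-1}$. Thus it carries $Z[2]$ above height
$2b$, through heights greater than $3/2$. The same holds for the
$\eta_0$-neighborhood of $Z[2]$, for some $\eta_0=\eta_0(\T,b)$.

Now move $X$ in three phases. First slide $\gamma$ along $A$ into $A[2]$, using
a Hamiltonian $x_1\kappa(\xi_1)$ cut off in $\N\cap\{\xi_1<5/2\}$. For small
$O'$, this maps $X$ into the $\eta_0$-neighborhood of $Z[2]$. Next apply the
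isotopy above. Finally apply the dilations $\delta_\lambda$ until the given
height is reached.

Cut off the last two Hamiltonians by a function with compact support in $\N$
that equals one on the trace of $X$ up to height $s'$. We can bound its
gradient, and hence the speed of the flow, independently of $s'$. A point that
reaches height $s'$ then ends above $cs'$. It suffices to take $s'$ large.
\end{proof}

\subsection{Orbits that meet a given open set}

\begin{lemma}\label{lem:hit}
Let $O\subset Y$ be open and nonempty. There is a homogeneous Hamiltonian $K$
such that $r$ and $K$ generate an action of a two-torus, and every orbit of this
action in $Y$ meets $O$.
\end{lemma}

\begin{proof}
The quotient $\bar Y=Y/g^\theta$ is a closed connected symplectic manifold of
dimension $d=2n-2$. Its Hamiltonian diffeomorphisms lift to contact maps that
preserve $r$. A circle of rotations with distinct positive weights acts on
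$\bar Y$ with finitely many fixed points. It suffices to find a Hamiltonian
image of the projection $\bar O$ that meets every orbit of this circle. We use
an invariant compatible metric. After a first diffeomorphism, $\bar O$ contains
disjoint balls of radius $3\eps$ about the fixed points.

For small $\delta$, choose a maximal $\delta$-separated family of orbits outside
the $\eps$-balls. It has $O(\delta^{1-d})$ members. Each has length bounded
below and comes within $20\delta$ of boundedly many others. Hence we can choose
one point on each, at mutual distances greater than $20\delta$. Every orbit
meets an $\eps$-ball or passes within $\delta$ of a chosen point.

Take Darboux balls of radius $2\delta$ about these points, from a compact family
of charts indexed by unitary frames. The balls centered within $2\eps$ of a
fixed point already lie in $\bar O$. Move the others, one at a time, to
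$20\delta$-separated positions in $\bar O$ outside the $2\eps$-balls. There is
room for about $\delta^{-d}$ of them. Use paths that avoid the
$\frac32\eps$-balls and stay $8\delta$ away from the other centers. The
resulting Hamiltonian diffeomorphism maps a set that meets every orbit into
$\bar O$.
\end{proof}

\subsection{Maps that depend on the potential}

Fix an admissible $H=c(t)\langle p\rangle+O(1)$, a set $\K=\K_l$, and a
reference potential $U\in\U_l$. Put $\vartheta(t)=-\int_t^1c$ and define on $P_*$
\[
 M_\psi(z)=\int_0^1(\psi-U)\bigl(\pi g^{\vartheta(t)+(t-1)h'(r)}z,\,t\bigr)\,dt .
\]
A \emph{disc} is a Lagrangian embedding $\iota:\{|x|\leq a\}\to P_*$. It defines
the \emph{kick}
\[
 \mathsf K^\iota_\psi(x,\xi)=\bigl(x,\xi-d(M_\psi\circ\iota)(x)\bigr).
\]
A \emph{program} is a product
$W_\psi=\Psi_m\mathsf K_\psi^{\iota_m}\cdots\Psi_1\mathsf K_\psi^{\iota_1}$.
Its discs are disjoint, and the maps $\Psi_i\in\Ham_c(\Int\widehat C_a)$ do not
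depend on $\psi$.

\begin{lemma}\label{lem:program}
Let $Q_\psi$, $\psi\in\K$, be time-one maps of Hamiltonians on $\HH$ with a
common compact support. Suppose that these Hamiltonians depend continuously on
$(t,\psi)$ in $C^2$ and are smooth for $\psi=U$. Let $a_0,\eps>0$. For all large
$a$ there is a program such that $W_U=Q_U$ and $W_\psi$ is $\eps$-close to
$Q_\psi$ on $\widehat C_{a_0}$ for all $\psi\in\K$. Its partial products map
$\widehat C_{a_0}$ into $\widehat C_{a/3}$. Its discs can be chosen to avoid
finitely many given discs.
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the linear span of the functions $\psi\mapsto dM_\psi(v)$,
$v\in TP_*$. We claim that $\mathcal L$ separates the points of $\K$. Suppose
that $M_\psi-M_{\psi'}$ is constant. Let $c_m(t)$ be the Fourier coefficients of
$\psi-\psi'$ along a great circle. For $m\neq0$,
\[
 \int_0^1c_m(t)e^{im\vartheta(t)}e^{im(t-1)\omega}\,dt=0
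\]
for all $\omega$ in the range of $h'$, which is an interval. The integral is
entire in $\omega$, so $c_m=0$. Thus $\psi-\psi'$ depends only on $t$, and it
vanishes by normalization.

Let $\mathsf t_c$ be translation by $c$ in $\xi_2$. For $\ell\in\mathcal L$ and
$K\in C_c^\infty(\HH)$, the flow of $K\circ\mathsf t_{\ell(\psi)}$ is
$\mathsf t_{-\ell(\psi)}\phi_K^t\mathsf t_{\ell(\psi)}$. Let $\mathfrak g$ be
the closed span of these Hamiltonians in the Euclidean $C^1$ norm, uniformly in
$\psi$. We keep all supports above one fixed positive height. Difference
quotients show that $\ell^m\partial_{\xi_2}^mK\in\mathfrak g$.

For large $c$, the function $K-J^{-1}\sum_{i=1}^JK\circ\mathsf t_{ic}$ is the
$\xi_2$-derivative of a compactly supported function. It tends to $K$ with all
derivatives as $J\to\infty$. Iterating, we get $\ell^mK\in\mathfrak g$. By
polarization and the Stone--Weierstrass theorem, $\mathfrak g$ contains
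$\phi(\psi)K$ for every $\phi\in C(\K)$. A partition of unity on $\K$ now shows
that $\mathfrak g$ contains the Hamiltonian of $Q_\psi$ at each time.

By Gronwall's inequality and the Trotter formula, $Q_\psi$ is therefore a
uniform limit of finite products of fixed maps in $\Ham_c(\HH)$ and translations
$\mathsf t_{dM_\psi(v)}$. Fix a close approximation, and take $a$ large compared
with its supports and translations. After a small perturbation, the vectors $v$
have distinct base points outside the given discs.

For each $v$ choose a Lagrangian embedding $\iota$ of a neighborhood of
$0\in\mathbb R^n$ with $d\iota_0(\partial_{x_2})=-v$. The discs
\[
 x\longmapsto\iota\Bigl(\frac{x_1+3ai}{J^2},\frac{x_2}{J},
 \frac{x_3}{J^2},\dots,\frac{x_n}{J^2}\Bigr),\qquad1\leq i\leq J,
\]
are disjoint. As $J\to\infty$, the product of their kicks tends uniformly to
$\mathsf t_{dM_\psi(v)}$. This gives a program close to $Q_\psi$. All kicks are
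trivial for $\psi=U$. Finally, compose $\Psi_m$ with the uniformly small map
$Q_UW_U^{-1}$.
\end{proof}

The next lemma shows that the error map can supply these kicks.

\begin{lemma}\label{lem:sensor}
Let $w_i$ be finitely many charts on $C_{4a}$ with disjoint images and with
$w_i(\widehat C_{4a})\subset\{r>R'\}$. Let $\iota_i$ be disjoint discs, and let
$\Theta_\infty$ be a contact map. For large $\Lambda$ there is
$\Theta\in\G(R')$, equal to $\Theta_\infty$ near infinity, such that
$\widehat\E_\psi=\Theta^{-1}\E_\psi^{H+h_\Lambda}\Theta$ has the following
limits as $\Lambda\to\infty$, uniformly in $z$ and in $\psi\in\K$:
\begin{enumerate}
\item $w_i^{-1}\widehat\E_\psi w_i(z)\to\mathsf K_\psi^{\iota_i}(z)$, if $z$
and $\mathsf K_\psi^{\iota_i}(z)$ lie in $\widehat C_{a/2}$;
\item $\widehat\E_\psi(z)\to\E_\psi^H(z)$, if $z$ and $\E^H_\psi(z)$ lie outside
all the sets $w_i(\widehat C_{4a})$.
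\end{enumerate}
\end{lemma}

\begin{proof}
Any finite family of disjoint discs can be moved to any other by
$\Ham_c(P_*)$. Indeed, we can shrink the discs, move them, and expand them, and
a Lagrangian isotopy of discs is exact. Hence there is a Hamiltonian
diffeomorphism $\Theta'$, generated away from the zero section and equal to
$\Theta_\infty$ near infinity, with $\Theta'w_i(x,dx_1)=\iota_i(x)$.

Choose a function $\omega$ with $1/2\leq\omega'\leq1$, such that
$\omega(s)=s+1$ for $s\leq1$ and $\omega(s)=s$ for large $s$. The symplectic map
\[
 (x,\xi)\longmapsto
 \bigl(x_1/\omega'(\xi_1/\Lambda),\,x',\,\Lambda\omega(\xi_1/\Lambda),\,\xi'\bigr)
\]
agrees on $\widehat C_a$ with an element of $\Ham_c(\Int\widehat C_{3a})$. To
see this, interpolate linearly between $\omega$ and the identity. Let $\Theta$
apply this element in each chart $w_i$, and then the map
$z\mapsto\Lambda\Theta'(z/\Lambda)$. On $\widehat C_a$ we have
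\[
 \Theta w_i(x,\xi)=\Lambda E_i(x,\xi/\Lambda).
\]
Here $E_i$ does not depend on $\Lambda$, is homogeneous near infinity, and
extends smoothly across $\xi=0$ with $E_i(x,0)=\iota_i(x)$.

After scaling by $\Lambda$, the flow of $H+h_\Lambda+U$ converges on $P_*$ to
that of $c(t)r+h(r)$, with uniformly bounded derivatives. In the coordinates
$\Theta w_i$, the Hamiltonian~\eqref{eq:error} thus has the form
$m_t(x,\xi/\Lambda)$. The function $m_t$ is bounded with two derivatives, and
$\int m_t\,dt\to M_\psi\circ E_i$ locally in $C^1$. So $\Delta x=O(1/\Lambda)$
and $\Delta\xi=O(1)$. At bounded heights,
$\Delta\xi\to-d(M_\psi\circ\iota_i)$. At large heights, a bounded change of
$\xi$ is small in the metric of $\HH$. This proves (1).

In (2), the two maps coincide for $r\leq c\Lambda$. For $r\geq c\Lambda$, both
move points by $O(1/\Lambda)$.
\end{proof}

\section{Channels}\label{sec:channel}

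For $\nu\in\{-1,0,1\}$, let $\tau_\nu$ be translation by $5\nu$ in $x_1$. The
three \emph{lanes} $\tau_\nu C_2\subset C_7$ are disjoint.

Near $Z$, the function $\operatorname{dist}(u_*(\cdot),u_*(Z))$ is invariant
under the flow of $\varrho$. The chart $u_*$ is bi-Lipschitz for the
scale-invariant metrics, with some constant $C_*\geq1$. For a tube $\T$ and
numbers $b,T$, set
\[
 \eta=\eta_0(\T,b)/(20\,C_*^2\,T).
\]

A channel carries a cone from high energy to low energy and back. The tall part
of the cone is carried almost exactly. In the next definition,
$R_0,\dots,R_{k-1}$ are numbers fixed at earlier stages.

\begin{definition}
Let $H$ be admissible and let $U\in\U_k$. A \emph{channel of rank $k$ and radius
$R$} for $(H,U)$ consists of:
\begin{itemize}
\item a map $F\in f_U^H\G(2R)$ that equals a contact map near infinity;
\item a tube $\T$ and numbers $T\geq2$, $a>10$, $b>5$, and $1/a<\beta<s$;
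\item charts $e_0,\dots,e_{T-1}$ on $C_{10}$ and $e_T$ on $C_a$, with disjoint
images $V_0,\dots,V_T$.
\end{itemize}
With $F_\psi=\E_\psi^HF$, we require the following.
\begin{enumerate}
\item[(C1)] $Fe_i=e_{i+1}$ on $C_{10}[s]$ for $i<T$. The sets
$e_0(C_{10}[\beta])$ and $e_T(\widehat C_a)$ lie in $\{r>2R\}$.
\item[(C2)] For $0<i<T$, we have $r\circ e_i<R$ at heights $\leq5s$ and
$r\circ e_i>2R$ at heights $\geq bs$. Near $\T$, each $e_i\tau_\nu$ is the
composition of $u_*$ with a rotation.
\item[(C3)] For $0<i\leq T$, the maps $e_i^{-1}(\E_\psi^H)^{\pm1}e_i$,
$\psi\in\K_{k+1}$, move the points of $C_9[s]$ by distances whose supremum is
less than $\eta$.
\item[(C4)] Let $\psi\in\K_k$, and let $w\in C_8[\beta]$ have height $\leq4s$.
Then $F_\psi^ie_0(w)\in\{r<R\}$ for $0<i<T$, and
$F_\psi^Te_0(w)\in e_T(\Int\widehat C_a)$.
\item[(C5)] Let $l<k$ and $\psi\in\K_l$, and let $w\in C_8$ have height $\beta$.
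Then $F_\psi^ie_0(w)\in\{r<R_l\}$ for some $0<i<T$.
\end{enumerate}
The channel \emph{clears} $J$ if $r\circ e_i>J$ on $C_{10}[s]$ for all $i$.
\end{definition}

Note that $F_\psi=f_\psi^H$ on $\{r\leq2R\}$. Above this level, $F$ is a map
that the next stage can realize. For fixed $F$, conditions (C3)--(C5) persist
under uniformly small changes of the error maps.

\begin{lemma}\label{lem:base}
There is $R_0$ with the following property. For every $U\in\U_0$ and every $J$,
there is an admissible $H$ with
$\partial_p^2H\geq\frac12\partial_p^2\langle p\rangle$ such that $(H,U)$ has a
channel of rank one that clears~$J$.
\end{lemma}

\begin{proof}
Let $H_0=\langle p\rangle$. Cutting off the inverse isotopy gives
$F_0\in f_U^{H_0}\G(2)$ that is the identity on $\{r\geq R'\}$, with $R'>2$
independent of $U$. By Lemma~\ref{lem:charts}(c), there are charts
$u_0,u_1,u_2$ on $C_{11}$ with disjoint images, and a tube, such that $u_1$
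satisfies the last part of (C2). Put
\[
 T=2,\quad a=11,\quad e_0=u_0\delta_\lambda,\quad e_1=u_1,\quad
 e_2=u_2\delta_\lambda .
\]
By~\eqref{eq:dilated}, we can fix $\beta>1$, independently of $U$ and
$\lambda$, so that the errors in (C3) are less than $1/10$ on $C_9[\beta/2]$.
We also require $e_i(C_{11}[\beta/2])\subset\{r>R'\}$. Let $R_0$ exceed
$r\circ e_1$ at heights $\leq2\beta$. Choose $b$ and the ratio $R/s$ as in (C2).
Then take $s$ large, and finally $\lambda$ large.

Lemma~\ref{lem:charts}(a) gives $\Phi\in\G(R')$ with $\Phi e_i=e_{i+1}$ on
$C_{10}[\beta/2]$. For every $N$, the map $F=F_0\Phi D_1^N$ satisfies
(C1)--(C5). Apply~\eqref{eq:split} to $(f_U^{H_0})^{-1}F_0\Phi$ with $R^*=2R$.
For large $N$, Lemmas~\ref{lem:convex} and~\ref{lem:insert} give $H$ with
$F\in f_U^H\G(2R)$, whose error maps are as close as we wish to those of~$H_0$.
\end{proof}

\section{The inductive step}\label{sec:step}

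\begin{proposition}\label{prop:step}
Let $U\in\U_l$, $l<k$, and $j\geq R_l$. Suppose that $(H,U)$ has a channel of
rank $k$ and radius $R=R_k$ that clears $j+1$. Let $m\in\mathbb N$,
$U_+\in\U_k$, and $J_+,\eps>0$. Let $\mathcal Z\subset P\times\mathbb T$ be
compact and disjoint from $\{r\geq R,\ t=0\}$.

Then there is an admissible $H_+$ such that $(H_+,U_+)$ has a channel of rank
$k+1$ and radius $R_+>2R$ that clears $J_+$. Moreover:
\begin{enumerate}
\item[(P1)] $H_+=H+h_\Lambda+G+v$. The function $G$ is convex and nonnegative.
Both $h_\Lambda$ and $G$ vanish on $\{r\leq R\}\cup\mathcal Z$. The function
$v$ has compact support, $\|v\|_{C^{k+2}}<\eps$, and
$\partial_p^2v\geq-\eps\,\partial_p^2\langle p\rangle$.
\item[(P2)] The map $f_U^{H_+}$ has a $(j,m)$-trap whose sets and orbit segments
lie in $\{r<R_+\}$.
\item[(P3)] If an orbit of $H_++\psi$, $\psi\in\K_k$, meets $\{r\leq R/2\}$ at a
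time $|t|\leq1/2$, then $r<R_+$ at time zero.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $D=D_R$. The construction involves an integer $N$, which is chosen in the
last step. All choices before then are independent of $N$.

\smallskip
\noindent\emph{Step 1. The finger and its three passes.}
By continuity, (C5) holds for all heights in an interval starting at $\beta$.
Fix $\beta'<s$ in the interior of this interval, and put
$\gamma=A\cap\{\beta'\leq\xi_1\leq3s\}$. The depth reached in lane $\nu$ is
\[
 d_\nu(w)=\min_{0<i<T}r\bigl(F^ie_0\tau_\nu w\bigr).
\]
It is less than $j$ at the lower end of $\gamma$, and greater than $j+1$ on
$C_1[s]$. Let $z_\nu$ be the highest point of $\gamma$ with $d_\nu=j+1/2$.

For $\nu=\pm1$, choose $c_\nu\in\Ham_c(\Int C_1\cap\{\xi_1<s\})$ that slides $A$
along itself. We require it to map the part of $\gamma$ below $z_0$ into a very
short segment just above $z_\nu$. Then $c_\nu(\gamma)\subset\gamma$. Put
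$c_0=\mathrm{id}$. Let $O\subset\T[\beta]$ be a thin open neighborhood of
$\gamma\cap\{\xi_1\leq s\}$, and set
\[
 \N=O\cup\Int\T[s]\cup\Int C_1[bs].
\]
If $O$ is thin enough, then $c_\nu(\N)\subset C_1[\beta]$ and, for $w\in\N$ and
$\nu=\pm1$,
\begin{equation}\label{eq:shallow}
 d_\nu(c_\nu w)>j,\qquad
 d_0(w)\leq j\ \Longrightarrow\ d_\nu(c_\nu w)<j+1 .
\end{equation}
Let $O'$ and $X$ be given by Lemma~\ref{lem:lift} for $\gamma$ and $\N$.

Define $\mathsf D$ on $\N$ to be $u_*^{-1}Du_*$ on $\N\cap\T$ and the identity
elsewhere. By (C2), it moves only points of $\T$ with heights in $(5s,bs)$. It
preserves $\N$, and $De_i\tau_\nu=e_i\tau_\nu\mathsf D$ on $\N$ for $0<i<T$.

Let $h_R^\infty$ be the affine function that agrees with $h_R$ on
$[2R,\infty)$. Multiply $(h_R-h_R^\infty)(\varrho)$ by a cutoff that is
invariant under the flow of $\varrho$, equals one near $\T[\beta]$, and is
supported close to $\T$, above a positive height. We obtain
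$K_0\in C_c^\infty(\HH)$. The slope of $h_R^\infty$ is a multiple of $2\pi$, so
\begin{equation}\label{eq:K0}
 \phi_{K_0}^1=\mathsf D\quad\text{on }\N .
\end{equation}

\smallskip
\noindent\emph{Step 2. Two programs.}
The first program enlarges the set of potentials for which the channel works.
Let $K_1$ be supported in $C_8\cap\{\beta<\xi_1<2s\}$. Let its flow slide each
$\tau_\nu\gamma$ upward along itself, reaching heights above $3s/2$ at time one.
The conclusion of (C4) holds on an open neighborhood of $\K_k$ in $\K_{k+1}$.
Choose $\theta:\K_{k+1}\to[0,1]$ equal to zero on $\K_k$ and to one outside this
neighborhood. We may take it to be a smooth function of finitely many linear
functionals. Set
\[
 \Pi_\psi=\phi_{K_1}^{\theta(\psi)},\qquad
 \mathsf P_\psi=e_T^{-1}F_\psi^Te_0\Pi_\psi .
\]
By (C1)--(C4), for every $\psi\in\K_{k+1}$ the map $\mathsf P_\psi$ sends
$X_1=C_8[2s]\cup\bigcup_\nu\tau_\nu\gamma$ into $\Int\widehat C_a$. For points
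of the three segments, the intermediate iterates lie in $\{r<R\}$.

We next construct a family $Q_\psi$ as in Lemma~\ref{lem:program}, with
$\K=\K_{k+1}$, such that
\begin{equation}\label{eq:Q}
 \begin{gathered}
 Q_U\mathsf P_U=\mathrm{id}\ \text{ on }C_8[\beta],\qquad
 Q_\psi\mathsf P_\psi=\mathrm{id}\ \text{ on each }\tau_\nu\gamma,\\
 Q_\psi\text{ moves the points of }C_7[5s/2]\text{ by at most }T\eta .
 \end{gathered}
\end{equation}
The embedding $\mathsf P_U$ of $C_8[\beta]$ is the identity above height $s$.
The embeddings $\delta_\lambda^{-1}\mathsf P_U\delta_\lambda$ join it to the
inclusion and fix $C_8[s]$. Since $C_8[\beta]$ is simply connected,
$\mathsf P_U$ extends to some $Q'\in\Ham_c(\HH)$.

Along the path $\psi_t=U+t(\psi-U)$, the maps $\mathsf P_{\psi_t}$ form a
Hamiltonian isotopy. Its Hamiltonian is the pull-back by $e_T$ of a function on
$P$ that is bounded with two derivatives, as in~\eqref{eq:error}. Multiply it by
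a compactly supported cutoff that equals one on $\widehat C_a$ up to height
$2s'$, with derivatives bounded independently of $s'$. The time-one map
$Q''_\psi$ satisfies $Q_\psi''Q'=\mathsf P_\psi$ on $X_1$ up to height $s'$. Put
$Q_\psi=(Q''_\psi Q')^{-1}$.

By (C1) and (C3), each point of $C_7[5s/2]$ is the $\mathsf P_\psi$-image of a
point of $C_8[2s]$ at distance at most $T\eta$. Above height $s'/2$, the map
$Q_\psi$ moves points by $O(1/s')$. Thus~\eqref{eq:Q} holds for large $s'$.

Lemma~\ref{lem:program} gives programs approximating $\Pi_\psi$ and $Q_\psi$ on
$\widehat C_a$. They are exact for $\psi=U$, and all their discs are disjoint.
Their accuracy is specified in Step~5 and depends only on the choices made so
far. We use the same large parameter $a_1$ for both, and require
$\widehat C_{a_1/3}$ to contain the supports of $K_0$ and $c_\nu$.

\smallskip
\noindent\emph{Step 3. The itinerary.}
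Consider the orbits of $H+\psi$, $\psi\in\K_k$, that meet $\{r\leq R/2\}$ at a
time $|t|\leq1/2$. Let $\mathcal C$ be the compact set of their positions at
time zero. Choose $R'>2R$ so large that $\{r<R'\}$ contains
$f_U^H(\mathcal C\cup\{r\leq2R\})$. We also require it to contain all points
$F_\psi^ie_0(w)$ and $FF_\psi^ie_0(w)$ with $i\leq T$, $\psi\in\K_{k+1}$, and
$w\in C_8[\beta]$ of height $\leq4s$. Finally, on $\{r\geq R'\}$ we require
$F^{-1}$ to be homogeneous, with values in $\{r>2R\}$.

A \emph{room} is a chart $w$ on $C_{4a_1}$ together with the set
$w(\widehat C_{4a_1})$, which must lie in $\{r>R'\}$. Using dilations, we can
choose any finite number of rooms whose images are disjoint from each other and
from all $V_i$. Each room carries a \emph{room map} in
$\Ham_c(\Int\widehat C_{a_1})$, which is the identity unless specified. Give
each factor $\Psi_i\mathsf K_\psi^{\iota_i}$ of the two programs its own room,
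with room map $\Psi_i$.

We also need \emph{untwisting rooms}. Fix one more room $w$ and replace it by the
charts
\[
 (x,\xi)\longmapsto w(x^{(i)}+\alpha x,\ \xi/\alpha),\qquad1\leq i\leq B .
\]
For small $\alpha$ we can make their images disjoint with $B\geq c\alpha^{-n}$.
Let $K_\alpha$ be the sum of the copies of $K_0$ in these rooms. On its support,
$r$ is comparable to $1/\alpha$. As a function of $(y,1/r)$, the quotient
$K_\alpha/r$ has size $O(\alpha)$ and varies on the scale $\alpha$. Hence
$\|K_\alpha\|=O(1/\alpha)$. Since $n>1$, we can fix $\alpha$ so that
\begin{equation}\label{eq:price}
 \frac{3T}{B}\,\|K_\alpha\|\leq\frac{\mu(R)}2 .
\end{equation}
Put $\Delta=\phi_{K_\alpha}^{-3(T-1)/B}$. From now on $N$ is a multiple of $2B$.

The \emph{itinerary} is the following list $u_0,\dots,u_{I+1}$ of charts on
$C_2$. It begins with two new rooms. Then, for $\nu=-1,0,1$ in turn, it contains:
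\begin{itemize}
\item a new room with room map $c_\nu$;
\item the rooms of the first program, the charts $e_1,\dots,e_T$, and the rooms
of the second program, all composed with $\tau_\nu$;
\item a new room with room map $c_\nu^{-1}$, followed by $m$ new rooms.
\end{itemize}
It ends with the $B$ untwisting rooms and two new rooms. The sets $u_i(C_2)$ are
disjoint.

Lemma~\ref{lem:charts}(a) gives $\Phi_1\in\G(2R)$ with the following properties.
It is the identity on $V_1\cup\dots\cup V_{T-1}$. If $u_{i+1}=e_1\tau_\nu$, then
$\Phi_1u_i=e_0\tau_\nu$ on $C_2[\beta]$. If $u_{i+1}$ comes from a room, then
$\Phi_1u_i=F^{-1}u_{i+1}$ on $C_2[\beta]$. In two cases we impose this last
identity on a larger set, for the charts without $\tau_\nu$: on $\widehat C_a$
for the step leaving $e_T$, and on $\widehat C_{a_1}$ between consecutive rooms
of a program. The lemma applies because $F^{-1}$ sends the cones of the rooms
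outside $V_0\cup\dots\cup V_{T-1}$.

Near infinity, $F\Phi_1$ is a contact map $\chi$ with $\chi u_i=u_{i+1}$. Take
the isotopy of Lemma~\ref{lem:charts}(b) for this list, and cut it off below a
high level. Its time-one map $\Phi_2$ is the identity on $u_i(C_2)$ for
$i\leq I$. At large heights, the partial products of the programs are close to
the identity. We place the cutoff so high that $\Phi_2$ also fixes the images of
$\tau_\nu C_1[\beta]$ under these partial products, in the program rooms, and the
corresponding images of a neighborhood of $\mathsf P_\psi(\tau_\nu\gamma)$ and
of $\mathsf P_U(\tau_\nu C_1[\beta])$, in $V_T$ and in the second program.

Let $\Phi_0$ be the product of the room maps, and set
\[
 F_1=F\,\Phi_1\Phi_2\Phi_0\,\Delta^ND^N .
\]
Outside a fixed compact set, $F_1$ does not depend on $N$. Thus the first $I+1$
iterates of a compact set are bounded uniformly in $N$.

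Follow a point $u_0(w)$, $w\in\N$, under $F_1$. By (C1), (C2), (C4),
and~\eqref{eq:Q}, each of the three passes acts on $w$ as
$\mathsf D^{(T-1)N}$. By~\eqref{eq:K0}, the untwisting rooms together act as
$\mathsf D^{-3(T-1)N}$. Therefore
\begin{equation}\label{eq:exact}
 F_1^Iu_0=u_I\quad\text{on }\N .
\end{equation}
For $0<i\leq I$, the set $F_1^iu_0(\N)$ misses the first room. Hence the sets
$F_1^iu_0(\N)$, $0\leq i\leq I$, are pairwise disjoint.

\smallskip
\noindent\emph{Step 4. The wall.}
Near infinity, $F_1=\Xi g^{2\pi/(I+2)}\Xi^{-1}$ for a contact map $\Xi$. The
image under $\Xi$ of a high level set of $r$ bounds a compact $F_1$-invariant
domain $\Omega_1$. We take $\{r\leq R'\}\subset\Int\Omega_1$. Choose $s_*\geq1$
so that $u_0(C_2[s_*])$ and $u_{I+1}(C_2[s_*])$ miss $\Omega_1$. By
Lemma~\ref{lem:lift}, there is $\sigma\in\Ham_c(\N)$ with
\[
 \sigma^{-1}(X)\subset C_1[2s_*].
\]
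Let $\sigma_i$ be the copy of $\sigma$ under the embedding $F_1^iu_0$. These
maps have disjoint supports, and $F_1^{-1}\sigma_{i+1}F_1=\sigma_i$. With
$S=\sigma_1\cdots\sigma_I$ we obtain
\begin{equation}\label{eq:F2}
 F_2:=SF_1S^{-1}=F_1\sigma_0\sigma_I^{-1}.
\end{equation}
By~\eqref{eq:exact}, the maps $\sigma_0$ and $\sigma_I$ are supported in rooms
and do not depend on $N$. The domain $\Omega=S(\Omega_1)$ is $F_2$-invariant.
Its boundary is the wall.

Let $z\in\{r\leq j\}\setminus\Int\Omega$. Then $z\in\supp S$, so
$z=F_1^iu_0(w)$ with $w\in\N$. By~\eqref{eq:shallow}, the point $z$ belongs to
the middle pass, and the other two passes of $w$ visit $\{r<j+1\}$. Between
these passes $F_2=F_1$. We conclude that
\begin{equation}\label{eq:return}
 \begin{gathered}
 \text{every point of }\{r\leq j\}\setminus\Int\Omega
 \text{ has a forward and a backward}\\
 F_2\text{-iterate of order at least }m\text{ in }\{r<j+1\}.
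 \end{gathered}
\end{equation}
If $w$ is the lower end of $\gamma$, then
$F_1^iu_0(w)=SF_1^iu_0(\sigma^{-1}w)$ lies outside $\Omega$ for $1\leq i\leq I$.
Thus $\{r<j+1\}$ is not contained in $\Omega$.

\smallskip
\noindent\emph{Step 5. Passage for all potentials.}
An \emph{$\eps_1$-orbit} for $\psi$ is a sequence whose steps have three parts.
First apply $F_2$. Next apply the kick of the room if the point is in a program
room, nothing if it is in another room, and $\E_\psi^H$ otherwise. Finally move
the point by at most $\eps_1$.

We claim that, for sufficiently accurate programs, there are $\lambda_0$ and
$\eps_1>0$, independent of $N$, with the following property. Let
$\psi\in\K_{k+1}$, and let $w\in\delta_{\lambda_0}(C_{10})$ have height at least
$\beta'$. Then $w\in X$, and every $\eps_1$-orbit starting at
$u_0(\sigma^{-1}w)$ follows the itinerary and lies in $u_I(X)$ after $I$ steps.
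If $w$ has height $\beta'$ and $\psi\in\K_{l'}$ with $l'\leq k$, then it visits
$\{r<R_{l'}\}$.

By~\eqref{eq:F2}, the first step takes the point to $u_1(w)$, up to the error.
Suppose first that $w\in\gamma$, that the programs are exact, and that there are
no errors. By~\eqref{eq:Q}, each pass returns $w$ to itself. Its iterates in the
old channel lie in $\{r<R\}$, where $F_2=F$. The untwisting rooms fix a
neighborhood of $\gamma$. Thus nothing depends on $N$ near this orbit, and it
ends at $u_I(w)$. It visits $\{r<R_{l'}\}$ in the middle pass, by (C4), (C5),
and $\theta=0$ on $\K_k$. By compactness of $\gamma\times\K_{k+1}$, the claim
follows for heights up to $3s$, with endpoint in $u_I(O')$.

For larger heights, $w$ is as close to $Z[3s]$ as we wish. The twists and the
untwisting rooms act by powers of $\mathsf D$. These preserve $Z[3s]$ and the
distance to it, when measured through $u_*$. In each pass, the old channel
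contributes errors of total size at most $T\eta$, by (C3). The map $Q_\psi$
contributes at most $T\eta$, and $\Pi_\psi$ and $c_\nu$ act trivially. All other
errors can be made smaller than $T\eta$ in total. So the point stays within
$10C_*^2T\eta<\eta_0$ of $Z[3s]$. This proves the claim.

\smallskip
\noindent\emph{Step 6. The new channel.}
Apply Lemma~\ref{lem:charts}(c) to the charts $u_i\delta_{\lambda_0}\tau_\nu$,
$1\leq i\leq I$. This gives a contact map $\Theta_\infty$ and a tube $\T_+$ near
which the conclusion holds. Apply Lemma~\ref{lem:sensor} to all rooms. For
program rooms use the discs of the programs. For the other rooms use discs so
small that their kicks are negligible. Fix $\Lambda$ large and put
\[
 H'=H+h_\Lambda,\qquad\E'_\psi=f_\psi^{H'}(f_U^{H'})^{-1}.
\]
The orbits of $\Theta^{-1}\E'_\psi\Theta F_2$ from the points in Step~5 are then
$\eps_1/2$-orbits. We also take $\Lambda$ so large that $h_\Lambda$ vanishes
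near $\mathcal Z$, near the orbits defining $\mathcal C$, and near the orbits of
$H+U$ from $\mathcal C\cup\{r\leq2R\}$ during one period.

We now change the reference potential. Cut off the Hamiltonian of
$(\E'_{U_+})^{-1}$ below a high level. Its time-one map $E\in\G(R')$ equals
$(\E'_{U_+})^{-1}$ near infinity and moves points by $O(1/r)$. We take the level
above $\Theta(\Omega\cup\supp S)$ for all $N$, and so high that inserting $E$
still gives $\eps_1$-orbits.

Next we raise the two ends of the channel. Let $\lambda$ be large. By cutting
off the dilations, we obtain a Hamiltonian diffeomorphism $\mathsf L$ supported
in $C_2[s_*]$. It is homogeneous near infinity and equals $\delta_\lambda$ on
$C_1[2s_*]$. Let $\Phi_{\rm out}$ be $\mathsf L$ in the chart $u_{I+1}$. Let
$\Phi_{\rm in}$ be $\mathsf L^{-1}\delta_\lambda\sigma^{-1}\delta_\lambda^{-1}$
in the chart $u_0$. Both are supported outside $\Omega_1\cup\supp S$, and
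$\Phi_{\rm in}u_0\delta_\lambda=u_0\sigma^{-1}$ on $X$. Define
\[
 F_\psi^+=\E'_\psi\,E\,\Theta\,\Phi_{\rm out}F_2\Phi_{\rm in}\,\Theta^{-1}.
\]
The map $F^+=F^+_{U_+}$ is a contact map near infinity, and $F_\psi^+$ is its
composition with the error map of $(H',U_+)$. Put $T_+=I+1$,
$\beta_+=\beta'/\lambda_0^2$, and
\[
 e_i^+=\Theta_\infty u_i\delta_{\lambda_0}\quad(0<i<T_+),\qquad
 e_i^+=\Theta_\infty u_i\delta_{\lambda\lambda_0}\quad(i=0,T_+).
\]

The remaining constants are chosen in the following order. The intermediate
charts determine $b_+$ and a ratio $R_+/s_+$ for which (C2) holds. This fixes
the new $\eta$. Then take $s_+$ large. Condition (C3) follows
from~\eqref{eq:dilated}, uniformly in $\lambda$. The channel clears $J_+$, and
the identities in (C1) hold above height $s_+$.

By Step~5, an orbit of $F_\psi^+$ from $e_0^+(C_8[\beta_+])$ follows the
itinerary when $\psi\in\K_{k+1}$. This gives (C5). If its initial height is at
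most a fixed large number, its intermediate iterates lie in a compact set
independent of $N$, $s_+$, and $\lambda$. For larger initial heights, up to
$4s_+$, they are close to the points $e_i^+(w)$. In both cases they lie in
$\{r<R_+\}$ when $s_+$ is large.

Before the last error is applied, the final point has $e_{T_+}^+$-coordinate in
$\delta_{\lambda_0}^{-1}(C_1[2s_*])$. By~\eqref{eq:dilated}, it then lies in
$\Int\widehat C_{a_+}$, with $a_+$ independent of $\lambda$. This is (C4).
Finally take $\lambda$ so large that $e^+_{T_+}$ is defined on $C_{a_+}$, with
image in $\Theta_\infty u_{I+1}(C_2)$, and that the rest of (C1) holds.

We also require $\{r<R_+\}$ to contain $\mathcal C$ and
$\Theta(\Omega_1\cup\supp S)$ for all $N$.

\smallskip
\noindent\emph{Step 7. The choice of $N$ and the trap.}
We have $F_\psi^+=f_\psi^{H'}\Psi$, where $\Psi=(f_U^{H'})^{-1}F_U^+$. The maps
$E,\Theta,\Phi_{\rm in},\Phi_{\rm out},\sigma_0,\sigma_I$ belong to $\G(R')$. By
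the choice of $R'$ and $\Lambda$,
\[
 \Psi=\Phi'\Delta^N\Phi''D^N,
\]
where $\Phi',\Phi''\in\G(2R)$ do not depend on $N$. By~\eqref{eq:split},
$\Psi\in\Psi_c\G(2R_+)$, where $\Psi_c=\Phi_c'\Delta^N\Phi_c''D^N$ and
$\Phi_c',\Phi_c''$ have compact support and do not depend on $N$.

In Lemma~\ref{lem:convex}, these two maps require a fixed number of twists.
By~\eqref{eq:price}, the map $\Delta^N$ requires at most $N/2$. Fix $N$ large.
Then $\Psi_c$ has a tame convex generator that vanishes on $\{r\leq R\}$.

Near $\Theta(\Omega)$, and along the orbit segments in~\eqref{eq:return}, we
have $F_U^+=\Theta F_2\Theta^{-1}$. The map $\Theta$ fixes $\{r\leq j+1\}$. If
the wall misses the connected set $\{r<j+1\}$, then by Step~4 this set lies
outside $\Omega$. In that case~\eqref{eq:return} shows that
$(\varnothing,\{r\leq j\})$ is a trap.

Otherwise, an open part of the wall lies in $\{r<j+1\}$. The map $\Theta S\Xi$
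conjugates $g^{2\pi/(I+2)}$ on a level set of $r$ to $F_U^+$ on
$\Theta(\partial\Omega)$. Apply Lemma~\ref{lem:hit} to the preimage of that open
part. Choose arbitrarily small $\alpha_1,\alpha_2$ such that
$g^{2\pi/(I+2)+\alpha_1}\phi_K^{\alpha_2}$ generates a dense subgroup of the
torus. Cut off $\alpha_1r+\alpha_2K$ near the level set and transport it by
$\Theta S\Xi$. Let $\Upsilon$ be the time-one map.

The map $\Upsilon F_U^+$ preserves $\Theta(\Omega)$. Every half-orbit on the
boundary visits $\{r<j+1\}$ infinitely often. For small $\alpha_i$,
property~\eqref{eq:return} persists. Let $\Gamma$ be a small compact
neighborhood of
\[
 \Theta(\partial\Omega)\cup\bigl(\{r\leq j\}\setminus\Int\Omega\bigr).
\]
Then $(\Theta(\Omega),\Gamma)$ is a $(j,m)$-trap for $\Upsilon F_U^+$.

We have $\Upsilon f_U^{H'}=f_U^{H''}$ for an arbitrarily small perturbation
$H''$ of $H'$. In the first case put $H''=H'$. The support of the perturbation
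lies in a compact set that does not depend on $N$, $s_+$, or $\lambda$. Taking
$s_+$ large in Step~6 therefore keeps (C1) exact when $F^+_\psi$ is replaced by
$f_\psi^{H''}\Psi$.

Apply Lemma~\ref{lem:insert} to $H''$, $\Psi_c$, $U_+$, and $R^*=2R_+$. For a
short enough duration, the resulting Hamiltonian $H_+$ satisfies (P1) and (P2).
The map $f_{U_+}^{H''}\Psi$ lies in $f_{U_+}^{H_+}\G(2R_+)$ and defines the new
channel.

It remains to check (P3). On $\{r\leq R'\}$, the maps $E$, $\Theta$, and
$\Phi_{\rm out}$ are trivial, and $F_2^{-1}=F_1^{-1}$ takes values in
$\Omega_1$. Hence
$\Psi^{-1}(\mathcal C)\subset\Theta(\Omega_1)\subset\{r<R_+\}$. At time zero, an
orbit in (P3) is arbitrarily close to $\mathcal C\cup\Psi^{-1}(\mathcal C)$.
This proves (P3).
\end{proof}

\section{Generic absence of escape}\label{sec:end}

We apply Proposition~\ref{prop:step} along a dense sequence of potentials and
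pass to the limit.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:diffusion}]
Choose a countable $C^\infty$-dense subset $\mathcal D_l$ of each $\U_l$. List
all quadruples $(l,U,i,m)$ with $U\in\mathcal D_l$ and $i,m\in\mathbb N$ as
$(l_k,U_k,i_k,m_k)_{k\geq1}$, in such a way that $l_k<k$. Put
$j_k=R_{l_k}+i_k$. This number is known before the channel of rank $k$ is built.

Lemma~\ref{lem:base} gives $H_1$, with a channel for $U_1$ that clears $j_1+1$.
Given $H_k$, with a channel of radius $R_k$, apply Proposition~\ref{prop:step}
with $U_+=U_{k+1}$ and $J_+=j_{k+1}+1$. This gives $H_{k+1}$. We choose the sets
$\mathcal Z_k$ to increase and to contain neighborhoods of the following compact
families of trajectories of $H_k+\psi$:
\begin{enumerate}
\item those used by the trap from the preceding stage, with $\psi=U_{k-1}$;
\item those in (P3) from the preceding stage, for times $|t|\leq3/4$;
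\item those in (C5) for the channel of rank $k$, from their visit to
$\{r<R_l\}$ until a time just before $T$ at which $r>R_k$.
\end{enumerate}
At integer times all these trajectories lie in $\{r<R_k\}$, as required. We
choose the numbers $\eps_k$ with sum less than $1/4$. We let them decrease so
fast that the three families persist under all later perturbations.

By (P1), the sequence $H_k$ converges in $C^\infty_{\rm loc}$ to a smooth
$1$-periodic Hamiltonian $H_\infty$. It satisfies
$\partial_p^2H_\infty\geq\frac14\partial_p^2\langle p\rangle$ and
$H_\infty\geq\sum_kh_{\Lambda_k}-C$. Each $h_{\Lambda_k}$ has slope at least
$2\pi$ near infinity, so $H_\infty$ is superlinear. Let $L_0$ be its Legendre
transform. Then $L_0$ is a Tonelli Lagrangian, and $L_0-\psi$ corresponds to
$H_\infty+\psi$.

Every smooth normalized $\psi$ lies in $\K_k$ for large $k$, and
$R_k\to\infty$. By the second family, every solution given at a time
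$|t|\leq1/2$ exists for $|t|\leq3/4$. By periodicity, the flow is complete. If
$\psi\in\U_l$, the third family gives orbits from $\{r<R_l\}$ to $\{r>R_k\}$
for every $k>l$. This proves Theorem~\ref{thm:diffusion}.

Let $\mathcal O_{l,i,m}$ be the set of $\psi\in\U_l$ for which
$f_\psi^{H_\infty}$ has an $(R_l+i,m)$-trap. This set is open. By the first
family it contains $\mathcal D_l$, so it is dense in $\U_l$. Suppose that
$\psi\in\bigcap_{i,m}\mathcal O_{l,i,m}$. Any orbit lies in $\{r\leq R_l+i\}$ at
time zero, for some $i$. Each of its two half-orbits is then bounded, or returns
to $\{r<R_l+i+1\}$ at arbitrarily large times $|t|$. Both lower limits in
Theorem~\ref{thm:main} are therefore finite.

The exceptional potentials are meager in each $\U_l$, and these open sets
exhaust the normalized potentials. Adding functions of $t$ and changing the sign
of $\psi$ preserve meagerness. This proves Theorem~\ref{thm:main}.
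\end{proof}

\end{document}
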